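\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vp}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

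\begin{document}

\title[Meandering spirals]{Hopf bifurcation to meandering Archimedean spirals for reaction diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rigidly rotating Archimedean spiral wave of a planar reaction diffusion system bifurcates to meandering spirals when a nonresonant pair of eigenvalues crosses the imaginary axis. The theorems of C.~Wulff and of B.~Sandstede, A.~Scheel and C.~Wulff on this transition need a spectral gap, which Archimedean spirals do not have. We solve a truncated equation in an exponentially weighted space and remove the truncation by a separate estimate in the supremum norm. The resulting branch is smooth and locally unique, and no Diophantine condition on its two frequencies is required. If the bifurcation is supercritical and there are no further unstable or critical eigenvalues, the meandering spirals are nonlinearly stable with asymptotic phase.
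\end{abstract}

\maketitle

\section{Introduction}
Spiral waves are patterns in planar media that rotate about a core and emit periodic wave trains. A spiral is called Archimedean if its arms become equidistant far from the core. Such waves are seen in chemical reactions and in cardiac tissue; the memoir \cite{SS3} develops their theory and surveys the literature.

When a parameter is varied, rigid rotation often gives way to \emph{meandering}, a motion with two frequencies in which the tip of the spiral traces out a flower. A standard model is
\begin{equation}\label{barkley}
u_t=\Delta u+\epsilon^{-1}u(1-u)\big(u-(v+\alpha_2)/\alpha_1\big),\qquad v_t=d\,\Delta v+u-v.
\end{equation}
Barkley \cite{B1,B2} identified the transition numerically as a Hopf bifurcation and explained the motion of the tip by Euclidean symmetry, see also \cite{FSSW,GLM}. Rigorous versions were obtained by Wulff \cite{W} by Lyapunov--Schmidt reduction, and by Sandstede, Scheel and Wulff \cite{SSW} by center manifold reduction. These theorems assume that the critical spectrum consists of finitely many isolated eigenvalues. For an Archimedean spiral of frequency $\omega_*$ this fails, because the essential spectrum contains $i\omega_*\ZZ$, see \cite{SS3}. The far field of the Hopf eigenfunctions was described in \cite{SS1,SS3}, but to our knowledge the existence of the bifurcating solutions has remained open. Hopf theorems without a spectral gap are known for localized inhomogeneities and for viscous shocks \cite{BKSS,SS2,TZ}. There the essential spectrum meets the imaginary axis only at the origin. For spirals, the multiples of the Hopf eigenvalue hit the set $i\omega_*\ZZ$ or come arbitrarily close to it.

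In Theorem~\ref{main} we prove the Hopf theorem for Archimedean spirals, including uniqueness, the shape of the far field and the exchange of stability. Our starting point is the treatment of combustion fronts by Latushkin, Schnaubelt and Yang \cite{LSY}, which builds on \cite{GLS,PW}. An exponential weight opens a spectral gap, and the nonlinearity has a small Lipschitz constant in the weighted norm as long as the unweighted norm is small. The latter norm is controlled separately, by the dynamics near the state at infinity. Our assumptions concern the given spiral and its spectrum. They exclude the resonant case, in which the spiral is expected to drift.

The main obstacle is the unweighted bound. In \cite{LSY} it comes from a product structure of the nonlinearity and from decay in time. Here there is no such structure, and the core forces the far field forever. We describe the far field by a phase that solves a viscous Hamilton--Jacobi equation, as in \cite{DSSS,HK}, and bound this phase by the maximum principle. Such equations were used to obtain $L^\infty$ bounds near wave trains and planar fronts by de~Rijk \cite{dR} and by de~Rijk and van~Winden \cite{dRW}. We couple the phase to the true solution by a weak feedback term, similar to those used in data assimilation \cite{AOT}. The feedback damps the neutral mode of the remainder. No Fourier expansion in time enters this step, and so no small divisors occur.

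Section~\ref{setting} contains the hypotheses and the linear estimates. The unweighted bound is shown in Section~\ref{far}, and the truncated equation is solved in Section~\ref{trunc}. Section~\ref{meander} is devoted to the main theorem and an example.

{\bf Notation.} We use polar coordinates $(r,\vp)$, the circle $\TT=\RR/2\pi\ZZ$, the mean value $[\,\cdot\,]$ over $\TT$, and the scalar product $\langle\cdot,\cdot\rangle$ of $\RR^n$. For $\eta\ge0$, the space $\cE_\eta$ has the norm $|v|_\eta=\operatorname{ess\,sup}\e^{-\eta r}|v|$. If the supremum is also taken over time, we write $\|v\|_\eta$. The letters $C$ and $\nu$ stand for positive constants whose values may vary. Solutions of parabolic equations are strong solutions growing at most exponentially in space.

\section{The setting}\label{setting}
Let $D$ be a positive diagonal matrix and $f\in C^\infty(\RR^n\times\RR,\RR^n)$. We study
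\begin{equation}\label{rd}
Y_t=D\Delta Y+f(Y,\mu),\qquad x\in\RR^2 .
\end{equation}
This is the \emph{laboratory frame}. In the \emph{rotating frame}, with angle $\vp-\omega t$, the term $\omega Y_\vp$ is added on the right. We keep the same symbol for a function in both frames, since its norms agree. Interior parabolic estimates are always applied in the laboratory frame, where they are uniform in $x$.

\begin{hypothesis}\label{Hwt}
For $\mu=0$ there is a nonconstant solution $u_\infty(k_*x_1-\omega_*t)$ of \eqref{rd}, where $u_\infty$ is $2\pi$-periodic and $k_*,\omega_*\ne0$. The operators
\[
L(\xi)=D\big((k_*\partial_\theta+i\xi_1)^2-\xi_2^2\big)+\omega_*\partial_\theta+f_Y(u_\infty,0),\qquad \xi\in\RR^2,
\]
on $L^2(\TT)^n$ have the following properties.
\begin{itemize}
\item[(a)] For $\xi\notin k_*\ZZ\times\{0\}$ the spectrum lies in the open left half plane. The same holds for $\xi=0$, except for an algebraically simple eigenvalue $0$.
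\item[(b)] This eigenvalue continues as $-ic\xi_1-d_\parallel\xi_1^2-d_\perp\xi_2^2+O(|\xi|^3)$ with $c,d_\parallel,d_\perp>0$.
\end{itemize}
\end{hypothesis}

Thus the wave train is diffusively stable in the plane and has positive group velocity $c$. Let $u_\infty^\ad$ span $\ker L(0)^*$, with $[\langle u_\infty^\ad,u_\infty'\rangle]=1$. Then $c=-2k_*[\langle u_\infty^\ad,Du_\infty''\rangle]$. Since $c\neq0$, the implicit function theorem gives smooth families $u_p$ and $k_p$, for $p=(\omega,\mu)$ near $p_*=(\omega_*,0)$, such that $k_p^2Du_p''+\omega u_p'+f(u_p,\mu)=0$ on $\TT$. We define $u_p^\ad$ accordingly. Omitting the index $p$, put $L=k^2D\partial_\theta^2+\omega\partial_\theta+f_Y(u,\mu)$ and consider
\begin{equation}\label{corr}
\begin{aligned}
LA&=-cu'-2kDu'',\\
LA_1&=d_\parallel u'-cA-Du'-2kDA',\\
LA_2&=d_\perp u'-Du',\\
LA_3&=q_1u'-cA'-Du''-2kDA''-\tfrac12f_{YY}(u,\mu)(A,A),\\
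LA_4&=q_2u'-Du'',\\
LA_5&=-2k\kappa Du''-kDu'.
\end{aligned}
\end{equation}
The Fredholm alternative determines in turn $c,d_\parallel,d_\perp,q_1,q_2$ and $\kappa=kd_\perp/c$, together with solutions $A,A_j$ orthogonal to $u^\ad$. All of them are smooth in $p$. At $p_*$ the first three constants are those of Hypothesis~\ref{Hwt}, because the first three equations say that $u'+i\xi_1A-\xi_1^2A_1-\xi_2^2A_2$ is an eigenfunction of $L(\xi)$ up to $O(|\xi|^3)$. We set
\begin{equation}\label{theta}
\theta_p=k_pr+\kappa_p\log r+\vp-\omega t .
\end{equation}

\begin{hypothesis}\label{Hsp}
There is a smooth solution $Y_*$ of $D\Delta Y+\omega_*Y_\vp+f(Y,0)=0$ on $\RR^2$ such that $Y_*-u_\infty(\theta_{p_*}|_{t=0})=O(1/r)$ as $r\to\infty$.
\end{hypothesis}

Expansions of this form are derived for nondegenerate Archimedean spirals in \cite[\S3.3]{SS3}. A change of frequency changes the wave number, so that nearby spirals are not uniformly close to $Y_*$. We compare them instead with the pattern
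\[
U_p=Y_*+\chi_0(r)\big(u_p(\theta_p)-u_\infty(\theta_{p_*})\big)\big|_{t=0},
\]
taken to be at rest in the frame rotating with frequency $\omega$. Here $\chi_0$ is smooth, vanishes near $0$ and equals $1$ for $r\ge1$. Hypothesis~\ref{Hsp} and interior estimates give
\begin{equation}\label{Uasy}
|U_p-u_p(\theta_p)|+|\nabla(U_p-u_p(\theta_p))|\le C/r,\qquad r\ge1 .
\end{equation}
All derivatives of $U_p$ with respect to $(x,p)$ grow at most polynomially.

Let $\cL_*=D\Delta+\omega_*\partial_\vp+f_Y(Y_*,0)$ on its maximal domain in $\cE_\eta$. By symmetry it has the eigenvalues $0$ and $\pm i\omega_*$, with eigenfunctions $V_0=\partial_\vp Y_*$ and $(\partial_{x_1}\pm i\partial_{x_2})Y_*$. An eigenvalue $\lambda$ is called \emph{simple} if the kernel of $\lambda-\cL_*$ is one dimensional and not contained in the range.

\begin{hypothesis}\label{Hhopf}
There is $\Omega_*>0$ with $\omega_*\notin\Omega_*\ZZ$ such that, for all small $\eta>0$, the numbers $0$ and $i\Omega_*$ are simple eigenvalues of $\cL_*$ in $\cE_\eta$, and $ij\Omega_*$ is not an eigenvalue for any integer $j\ge2$.
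\end{hypothesis}

We fix an eigenfunction $V_1$ for $i\Omega_*$. The next assumption is needed only for stability.

\begin{hypothesis}\label{Hstab}
For all small $\eta>0$, the eigenvalues of $\cL_*$ in $\cE_\eta$ with $\re\lambda\ge0$ are $0$, $\pm i\omega_*$ and $\pm i\Omega_*$, and they are simple.
\end{hypothesis}

Hypotheses~\ref{Hwt}--\ref{Hhopf} are in force from now on. Let $\Phi(t,s)$ be the evolution family of
\begin{equation}\label{linwt}
v_t=D\Delta v+f_Y(u_\infty(\theta(t)),0)v,\qquad \theta(t)=k_*x_1-\omega_*t,
\end{equation}
and let $\cG_t$ be the Gaussian with $\hat\cG_t(\xi)=\exp(-t(ic\xi_1+d_\parallel\xi_1^2+d_\perp\xi_2^2))$, at $p=p_*$.

\begin{lemma}\label{Lwt}
\textup{(a)} The family $\Phi(t,s)$, $t\ge s$, is bounded on $L^\infty$, and
\[
\big|\Phi(t,s)v-u_\infty'(\theta(t))\,\cG_{t-s}*\langle u_\infty^\ad(\theta(s)),v\rangle\big|_0\le C(1+t-s)^{-1/2}|v|_0 .
\]
\textup{(b)} For every small $\eta>0$ there is $T>0$ such that $|v|\le\e^{\eta x_1}$ implies $|\Phi(s+T,s)v|\le\frac12\e^{\eta x_1}$ for all $s$.
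\end{lemma}

\begin{proof}
(a) We may take $s=0$ and $t\ge3$. The operator $\Phi(t,0)$ has the symbol $(\e^{tL(\xi)}I)(\theta(t))$. The norm on $L^\infty$ of an operator with a given symbol is at most the supremum over $x$ of the $L^1$ norm of the inverse Fourier transform of the symbol. Choose $\chi\in C_c^\infty(-|k_*|,|k_*|)$ with $\sum_j\chi(\xi_1-jk_*)=1$. Put $P_0=u_\infty'[\langle u_\infty^\ad,\cdot\rangle]$ and
\[
M_t(\xi)=\chi(\xi_1)\e^{tL(\xi)}-\hat\cG_t(\xi)P_0 .
\]
Since $L(\xi_1+jk_*,\xi_2)=\e^{-ij\theta}L(\xi)\e^{ij\theta}-ij\omega_*$, the difference in (a) has the symbol
\[
\sum_{j\in\ZZ}\e^{-ijk_*x_1}m_j(\xi_1-jk_*,\xi_2),\qquad m_j(\xi)=\big(M_t(\xi)\e^{ij\cdot}I\big)(\theta(t)).
\]
We claim that
\begin{equation}\label{Mt}
\|\partial_\xi^\alpha M_t(\xi)\|_{H^{-2}(\TT)\to H^1(\TT)}\le Ct^{(|\alpha|-1)/2}\e^{-\nu t|\xi|^2},\qquad|\alpha|\le2 .
\end{equation}
Near $\xi=0$ we split off the simple eigenvalue. The complementary part is $O(\e^{-\nu t})$, and the critical part differs from $\hat\cG_tP_0$ by $O((|\xi|+t|\xi|^3)\e^{-\nu t|\xi|^2})$. On compact subsets of $(\operatorname{supp}\chi\times\RR)\setminus\{0\}$, Hypothesis~\ref{Hwt}(a) gives uniform exponential decay. For large $|\xi_2|$ the energy estimate gives the bound $C\e^{-\nu t|\xi|^2}$. These bounds persist if $|\im\xi|$ is at most a small multiple of $t^{-1/2}$, so that Cauchy's formula controls the derivatives. Parabolic smoothing on the first and the last unit time interval accounts for the spaces. This proves \eqref{Mt}. The Carlson--Beurling inequality $\|\check m\|_{L^1}\le C\|m\|_{L^2}^{1/2}\|\nabla^2m\|_{L^2}^{1/2}$ on $\RR^2$ now yields $\|\check m_j\|_{L^1}\le Ct^{-1/2}(1+j^2)^{-1}$, and we sum over $j$.

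(b) By Gronwall's inequality, $|v(y)|\le\e^{|y-x|}$ implies $|\Phi(s+T,s)v|(x)\le C\e^{C_1T}$. Let $M=2C_1+2$, $\eta\le1/2$ and $T=N/\eta$. We apply (a) to the part of $v$ supported in $|y-x|\le MT$ and the preceding bound to the rest. It follows that
\[
\e^{-\eta x_1}|\Phi(s+T,s)v|(x)\le C\big(\e^{-cN+d_\parallel\eta N}+T^{-1/2}\e^{MN}+\e^{-T}\big).
\]
It remains to choose first $N$ large and then $\eta$ small.
\end{proof}

We fix $\eta_0>0$ such that part (b) and the hypotheses apply for $0<\eta\le\eta_0$.

To separate the far field from the core, we continue the exterior of a large disc to a surface without a core. Take a smooth $\rho_1\ge1/2$ with $\rho_1(s)=|s|$ for $|s|\ge1$, and set $\rho(r)=R\rho_1(r/R)$. Let $\Sigma_R=\RR\times\TT$ carry the metric $\mathrm dr^2+\rho^2\mathrm d\vp^2$. Its part $r\ge R$ is the exterior of the disc of radius $R$. On $\Sigma_R$ we write
\[
\partial_1=\partial_r,\qquad\partial_2=\rho^{-1}\partial_\vp,\qquad h=\rho'/\rho,\qquad\Delta=\partial_1^2+h\partial_1+\partial_2^2,
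\]
let $\nabla^j$ collect all products of $j$ factors $\partial_1,\partial_2$, and replace $\log r$ by $\log\rho$ in \eqref{theta}. Note that $\rho\ge R/2$ and $|\rho^{(j)}|\le C\rho^{1-j}$. The weight $\e^{-\eta r}$ is used for all $r\in\RR$.

\begin{remark}\label{freeze}
We will repeatedly freeze coefficients. Let $p_j\to p_*$, and take points $(r_j,\vp_j,t_j)$ either in the plane with $r_j\to\infty$ (here $\rho=r$), or on $\Sigma_{R_j}$ with $R_j\to\infty$. In the variables $y=(r-r_j,\rho(r_j)(\vp-\vp_j))$ and $t-t_j$, the Laplacian converges locally to the Euclidean one, and $\rho/\rho(r_j)\to1$. Along a subsequence, $\theta_{p_j}$ converges modulo $2\pi$ to $k_*y_1-\omega_*t$ plus a constant, which a translation removes. By interior $W^{2,1}_q$ estimates, locally bounded solutions with locally bounded right hand sides have a locally uniformly convergent subsequence. \hfill$\Diamond$
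\end{remark}

Next we consider, for a matrix function $B$ and $\sigma\in\mathbb C$, the equation
\begin{equation}\label{linB}
z_t=D\Delta z+(B-\sigma)z+g .
\end{equation}
A Neumann series around the heat operator gives a number $\sigma_0>1$ with the following property. If $\re\sigma\ge\sigma_0-1$, $\eta\le\eta_0$, $|B-f_Y(U_p,\mu)|\le1$ and $\|g\|_\eta<\infty$, then \eqref{linB} has exactly one solution on $\RR^2\times\RR$ with $\|z\|_\eta<\infty$.

\begin{lemma}\label{Lweight}
For $0<\eta\le\eta_0$ there are $\delta_\eta,r_\eta,C_\eta>0$ such that the following holds. Let $|p-p_*|\le\delta_\eta$ and $-\delta_\eta\le\re\sigma\le\sigma_0$, and let $z$ solve \eqref{linB} for $-\infty<t\le T$ with $\|z\|_\eta<\infty$.
\begin{itemize}
\item[(a)] In the plane, if $|B-f_Y(U_p,\mu)|\le\delta_\eta$, then $\|z\|_\eta\le C_\eta(\|g\|_\eta+\sup_{r\le r_\eta}|z|)$.
\item[(b)] On $\Sigma_R$ with $R\ge r_\eta$, if $|B-f_Y(u_p(\theta_p),\mu)|\le\delta_\eta$, then $\|z\|_\eta\le C_\eta\|g\|_\eta$.
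\end{itemize}
\end{lemma}

\begin{proof}
Multiplying by $\e^{it\im\sigma}$, we may assume that $\sigma$ is real. Suppose that there are counterexamples $z_j$ with $\|z_j\|_\eta=1$ for $\delta_\eta=1/j$ and $r_\eta=C_\eta=j$. Choose points where $\e^{-\eta r_j}|z_j|\ge1/2$. In case (a) we have $r_j\to\infty$. By Remark~\ref{freeze} and \eqref{Uasy}, a subsequence of $\e^{-\eta r_j}z_j$ converges to a nonzero function $z$ with $|z|\le\e^{\eta y_1}$ for $t\le0$. It satisfies $z(t)=\e^{-\sigma(t-s)}\Phi(t,s)z(s)$ with some $\sigma\ge0$. Letting $s\to-\infty$, we contradict Lemma~\ref{Lwt}(b).
\end{proof}

Let $z_t=D\Delta z+Bz$ for $t\ge0$, with $B$ as in the lemma and $|z(0)|_\eta<\infty$. Let $0<\nu\le\delta_\eta$. We apply the lemma to $\e^{\nu t}z$ times a cutoff that rises from $0$ to $1$ on $[\frac12,1]$, and obtain
\begin{equation}\label{ivp}
\e^{\nu t}|z(t)|_\eta\le C|z(0)|_\eta+C\sup\{\e^{\nu s}|z(x,s)|:r\le r_\eta,\ \tfrac12\le s\le t\}.
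\end{equation}
On $\Sigma_R$ the last term is absent.

Finally we truncate the nonlinearity. Let $\vartheta\in C_c^\infty(\RR^n)$ equal $1$ on the unit ball. With $v=Y-U_p$, define
\[
\tilde f(x,Y,p)=f(U_p,\mu)+f_Y(U_p,\mu)v+\vartheta(v/\delta)\big(f(Y,\mu)-f(U_p,\mu)-f_Y(U_p,\mu)v\big).
\]
Then
\begin{equation}\label{cut}
\tilde f=f\ \text{ if }|v|\le\delta,\qquad|\tilde f_Y-f_Y(U_p,\mu)|\le C\delta,\qquad|\tilde f_{YY}|\le C .
\end{equation}
Unless stated otherwise, $\eta=\eta_0/2$ from now on, and $\delta$ is so small that the bound $C\delta$ in \eqref{cut} is less than $\frac12\min\{\delta_\eta,\delta_{2\eta}\}$.

\section{The far field}\label{far}
In this section we show that a solution of the truncated equation which is close to $U_p$ on a large disc is close to $U_p$ everywhere. We first work on $\Sigma_R$. We use a large length $\ell$ and put $\gamma=\ell^{-4}$. The radius $R$ is large depending on $\ell$, and $|p-p_*|\le1/R$. The constants in Lemmas~\ref{Lres}--\ref{Lfeed} do not depend on $\ell$, $R$ or $T$.

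Write $\psi_i=\partial_i\psi$. We consider the phase equation
\begin{equation}\label{HJ}
\psi_t+c\psi_1=d_\parallel\psi_{11}+d_\perp\psi_{22}+q_1\psi_1^2+q_2\psi_2^2+F,\qquad 0\le t\le T,
\end{equation}
with a forcing term such that
\begin{equation}\label{F}
|\nabla^jF|\le H\ell^{-j}\rho^{-3/2},\qquad0\le j\le3,
\end{equation}
for some $H\le1$. The phase is measured by
\[
\Pi=\sup_{0\le t\le T}\ \sup_{\Sigma_R}\ \sum_{j=0}^4\rho^{\min\{j,3\}/2}|\nabla^j\psi| .
\]
Evaluating all periodic functions at $\Theta=\theta_p+\psi$, we set
\[
W[\psi]=u_p+\psi_1A+\psi_{11}A_1+\psi_{22}A_2+\psi_1^2A_3+\psi_2^2A_4+hA_5 .
\]

\begin{lemma}\label{Lres}
If \eqref{HJ} and \eqref{F} hold and $\Pi\le1$, then
\begin{gather*}
\partial_tW[\psi]-D\Delta W[\psi]-f(W[\psi],\mu)=Fu_p'(\Theta)+\cR,\\
|\cR|\le C(\Pi+H/\ell)\rho^{-3/2}+C\rho^{-2}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\simeq$ denote equality up to terms with the stated bound. Let $S$ be the sum of the last five terms of $W[\psi]$, with primes acting on the $A_j$ only. We have
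\[
|\nabla\Theta|^2\simeq k^2+2k\psi_1+\psi_1^2+\psi_2^2+2k\kappa h,\qquad\Delta\Theta\simeq kh+\psi_{11}+\psi_{22}.
\]
By \eqref{HJ}, $\partial_t\psi_1\simeq-c\psi_{11}$. Moreover, $\partial_t$, $\nabla$ and $\nabla^2$ applied to any of $\psi_{11},\psi_{22},\psi_1^2,\psi_2^2,h$ give terms $\simeq0$. Hence
\begin{align*}
\partial_tW[\psi]&\simeq(\psi_t-\omega)u'-\omega\psi_1A'-c\psi_{11}A-c\psi_1^2A'-\omega S',\\
\Delta W[\psi]&\simeq|\nabla\Theta|^2u''+(\Delta\Theta)u'+(k^2\psi_1+2k\psi_1^2)A''+2k\psi_{11}A'+k^2S'',\\
f(W[\psi],\mu)&\simeq f(u,\mu)+f_Y(u,\mu)(\psi_1A+S)+\tfrac12\psi_1^2f_{YY}(u,\mu)(A,A).
\end{align*}
We insert \eqref{HJ} for $\psi_t$. The coefficients of $\psi_1,\psi_{11},\psi_{22},\psi_1^2,\psi_2^2$ and $h$ then vanish by the six equations \eqref{corr}.
\end{proof}

\begin{lemma}\label{Lphase}
If \eqref{HJ} and \eqref{F} hold, $\psi(0)=0$ and $\Pi<\infty$, then $\Pi\le C(H/\ell+\Pi^2)$.
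\end{lemma}

\begin{proof}
Let $\bar\psi(r)=4Hc^{-1}\int_{-\infty}^r\rho^{-3/2}$. Then $c\bar\psi'=4H\rho^{-3/2}$, while $|\bar\psi''|+|\bar\psi'|^2\le CH\rho^{-5/2}$. For large $R$, therefore, $\bar\psi$ is a supersolution and $-\bar\psi$ a subsolution of \eqref{HJ}. The maximum principle yields $|\psi|\le CHR^{-1/2}\le CH/\ell$.

Extend $\psi$ and $F$ by zero to $t<0$. Given $(r_0,\vp_0,t_0)$, put $\Lambda^2=\epsilon_1\rho(r_0)$ and
\[
r=r_0+c\Lambda^2s+\Lambda y_1,\qquad\vp=\vp_0+\Lambda y_2/\rho(r_0),\qquad t=t_0+\Lambda^2s,
\]
for $|y|<1$ and $-1<s\le0$. We fix $\epsilon_1$ so small that $\rho$ is comparable to $\rho(r_0)$ on this cylinder, and we may assume $\Lambda\ge\ell$. In these variables the drift disappears, and \eqref{HJ} becomes a uniformly parabolic equation with uniformly smooth coefficients. Its right hand side is $\Lambda^2F+N$, with $N$ quadratic in $\nabla_y\psi$. Taking norms in $y$, uniformly in $s$, we have
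\[
\|\Lambda^2F\|_{C^j}\le CH\Lambda^{-1}(\Lambda/\ell)^j\quad(j\le3),\qquad\|N\|_{C^2}+\Lambda^{-1}\|N\|_{C^3}\le C\Pi^2 .
\]
We use the interior Schauder estimate in the form that needs no regularity in time \cite{Br}: on the half cylinder, the $C^{j+5/2}$ norm of a solution is bounded by its supremum and the $C^{j+1/2}$ norm of the right hand side on the full cylinder.

Let $\psi^\flat$ solve the linear equation with right hand side $\Lambda^2F$ and zero data on the parabolic boundary. Then $|\psi^\flat|\le CH/\Lambda$, and $\|\psi^\flat\|_{C^{j+5/2}}\le CH\Lambda^{-1}(\Lambda/\ell)^{j+1/2}$ on the half cylinder for $j=0,1,2$. Interpolating between consecutive values of $j$, we get
\[
\|\psi^\flat\|_{C^3}+\Lambda^{-1}\|\psi^\flat\|_{C^4}\le CH/\ell .
\]
The function $\psi-\psi^\flat$ has the right hand side $N$, so the same expression for it is at most $C(H/\ell+\Pi^2)$. Scaling back gives the claim.
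\end{proof}

Let $K_\ell=\ell^{-2}K_1(\cdot/\ell)$, where $K_1\in C_c^\infty(\RR^2)$ has integral one. We define the local phase error of a function $w$ by
\[
(Kw)(r,\vp,t)=\int_{\RR^2}K_\ell(y)\,\langle u_p^\ad(\theta_p),w\rangle\big(r-y_1,\vp-y_2/\rho(r),t\big)\dd y .
\]
After a change of variables all derivatives fall on the kernel, and thus
\begin{equation}\label{K}
|\nabla^jKw|\le C_j\ell^{-j}\rho^{-3/2}\sup\rho^{3/2}|w| .
\end{equation}

\begin{lemma}\label{Lfeed}
Let $\rho^{3/2}w$ be bounded on $\Sigma_R\times(-\infty,T]$ and
\begin{equation}\label{feed}
w_t=D\Delta w+f_Y(u_p(\theta_p),\mu)w-\gamma u_p'(\theta_p)Kw+G .
\end{equation}
Then $\gamma\sup\rho^{3/2}|w|\le C\sup\rho^{3/2}|G|$.
\end{lemma}

\begin{proof}
We first treat a bounded solution, for $t\le0$, of the frozen equation on $\RR^2$. There $Kw=K_\ell*z$ with $z=\langle u_\infty^\ad,w\rangle$. Putting $\tilde w=w-u_\infty'Kw$, we have
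\[
w(t)=\int_0^\infty\e^{-\gamma s}\Phi(t,t-s)(\gamma\tilde w+G)(t-s)\dd s .
\]
The function $\langle u_\infty^\ad,u_\infty'\rangle-1$ has mean zero, so it equals $\partial_{x_1}J$ for a bounded $J$. Hence
\[
\langle u_\infty^\ad,\tilde w\rangle=(z-K_\ell*z)-\partial_{x_1}(J\,K_\ell*z)+J\,\partial_{x_1}K_\ell*z .
\]
Since $\|\nabla\cG_s\|_{L^1}\le Cs^{-1/2}$, Lemma~\ref{Lwt}(a) gives
\[
|\Phi(t,t-s)\tilde w(t-s)|_0\le C(\ell s^{-1/2}+\ell^{-1})\|w\|_0 .
\]
Because $\ell\gamma^{1/2}=\ell^{-1}$, integration leads to $\|w\|_0\le C\ell^{-1}\|w\|_0+C\gamma^{-1}\|G\|_0$. For large $\ell$ we conclude that $\gamma\|w\|_0\le C_1\|G\|_0$, with $C_1$ independent of $\ell$.

Now fix $\ell$ and suppose that the lemma fails with $C=3C_1$ for a sequence $R_j\to\infty$. Normalize $\sup\rho^{3/2}|w_j|=1$ and freeze coefficients at points where $\rho^{3/2}|w_j|\ge1/2$. A subsequence of $\rho(r_j)^{3/2}w_j$ converges to a solution of the frozen equation with $1/2\le\|w\|_0\le1$ and $\|G\|_0\le\gamma/(3C_1)$. This is impossible.
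\end{proof}

\begin{lemma}\label{Lglobal}
Let $M>0$, let $R$ be sufficiently large, $|p-p_*|\le1/R$ and $|g|\le M\rho^{-2}$. Then the solution of
\[
Y_t=D\Delta Y+f(Y,\mu)+g\quad\text{on }\Sigma_R,\qquad Y(t_0)=W[0](t_0),
\]
exists for all $t\ge t_0$. There is a function $\psi$ such that
\begin{equation}\label{global}
|\psi|+\rho^{1/2}\big(|Y-u_p(\theta_p+\psi)|+|\nabla\psi|+|\psi_t|\big)\le CR^{-1/2},
\end{equation}
where $C$ does not depend on $R$, $p$ or $t_0$.
\end{lemma}

\begin{proof}
After a rotation we may take $t_0=0$. Together with $Y$ we solve \eqref{HJ} with
\[
\psi(0)=0,\qquad F=\gamma Kw,\qquad w=Y-W[\psi].
\]
Since $K$ is smoothing, this is a semilinear parabolic system. It is locally well posed for the norm $\sup\rho^{3/2}(|Y-W[0]|+\sum_{j\le4}|\nabla^j\psi|)$, because the residual of $W[0]$ is $O(\rho^{-2})$. The quantities $\Pi$ and $E=\sup_{t\le T}\sup\rho^{3/2}|w|$ are continuous in $T$ and vanish at $T=0$. The solution continues as long as they are bounded, since \eqref{HJ} can then be read as a linear equation with bounded coefficients and a forcing term controlled by \eqref{K}.

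Assume that $E+\Pi\le\epsilon$ for a small $\epsilon$. By \eqref{K}, condition \eqref{F} holds with $H=C\gamma E$, and Lemma~\ref{Lphase} gives $\Pi\le C\gamma E/\ell$. Lemma~\ref{Lres} shows that $w$, extended by zero to $t<0$, satisfies \eqref{feed}, where for $t>0$
\[
G=f(Y,\mu)-f(W[\psi],\mu)-f_Y(u_p(\theta_p),\mu)w-F\big(u_p'(\Theta)-u_p'(\theta_p)\big)+g-\cR .
\]
We have $|W[\psi]-u_p(\theta_p)|\le C(\Pi+R^{-1})$. Lemma~\ref{Lfeed} therefore yields
\[
\gamma E\le C\big(\gamma E/\ell+(\epsilon+R^{-1})E+(1+M)R^{-1/2}\big)
\]
with $C$ independent of $\ell$. We fix $\ell\ge4C$, then $\epsilon\le\gamma/(8C)$, and finally take $R$ large. It follows that $E+\Pi\le C'R^{-1/2}<\epsilon$. By continuity this bound holds for all $T$. Combined with \eqref{HJ}, it implies \eqref{global}.
\end{proof}

We can now return to the plane.

\begin{proposition}\label{tube}
Let $R$ be sufficiently large and $|p-p_*|\le1/R$. Let $Y$ solve $Y_t=D\Delta Y+\tilde f+g_0$ on $\RR^2\times\RR$, where $\|Y\|_\eta<\infty$ and $|g_0|\le(1+r)^{-2}$. Suppose that
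\begin{equation}\label{core}
|Y-U_p|+|\nabla(Y-U_p)|\le1/R\qquad\text{for }r\le2R,\ t\in\RR .
\end{equation}
Then $\|Y-U_p\|_0\le CR^{-1/2}\le\delta/2$ with $C$ independent of $R$. Moreover, there is a bounded Lipschitz function $\psi$ such that
\begin{equation}\label{arch}
|Y-u_p(\theta_p+\psi)|+|\nabla\psi|+|\psi_t|\le Cr^{-1/2}\qquad\text{for }r\ge2R,\ t\in\RR .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi=\chi(r/R)$ be a smooth cutoff with $\chi=0$ for $r\le R$ and $\chi=1$ for $r\ge2R$. On $\Sigma_R$ put $W=W[0]$ and $\hat Y=W+\chi(Y-W)$. Define $g=\hat Y_t-D\Delta\hat Y-f(\hat Y,\mu)$ for $r<2R$, and $g=g_0$ for $r\ge2R$. On the annulus $R\le r\le2R$, the function $Y-W$ and its gradient are $O(1/R)$ by \eqref{Uasy} and \eqref{core}. There $g$ is the sum of $(1-\chi)$ times the residual of $W$, of $\chi g_0$, of the commutator $-D[\Delta,\chi](Y-W)$, and of a term $O(|Y-W|^2)$. Hence $|g|\le M\rho^{-2}$ on $\Sigma_R$, with $M$ independent of $R$.

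Let $Y^{t_0}$ be the solution from Lemma~\ref{Lglobal} for this $g$. For $r\ge2R$ it lies within $CR^{-1/2}\le\delta$ of $U_p$, so that $f$ and $\tilde f$ agree on it. By \eqref{cut} and the mean value theorem, $z=\hat Y-Y^{t_0}$ thus solves $z_t=D\Delta z+Bz$ on $\Sigma_R$ with $|B-f_Y(u_p(\theta_p),\mu)|\le\delta_\eta$. Its initial value vanishes for $r\le R$, and $|z(t_0)|_\eta$ is bounded independently of $t_0$. Estimate \eqref{ivp} on $\Sigma_R$ shows that $Y^{t_0}\to\hat Y$ locally uniformly as $t_0\to-\infty$. The assertions follow from \eqref{global}, \eqref{Uasy} and the Arzel\`a--Ascoli theorem.
\end{proof}

\section{The truncated problem}\label{trunc}
We look for solutions that are $2\pi$-periodic in $\tau=\Omega t$ in the rotating frame. Let $\cX_\eta$ be the space of functions on $\RR^2\times\TT$ with $\|v\|_\eta<\infty$. We equip the operators
\[
\cA=\Omega\partial_\tau-D\Delta-\omega\partial_\vp-B(x,\tau),\qquad\cA_*=\Omega_*\partial_\tau-\cL_*
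\]
with their maximal domains in $\cX_\eta$ and the graph norms. A linear functional is called \emph{local} if it is continuous for locally uniform convergence. The operator $\cA$ does not depend continuously on $p$ in norm, and the next lemma replaces the usual perturbation argument.

\begin{lemma}\label{Lborder}
Let $0<\eta\le\eta_0$ and $0\le\re\sigma_*\le\sigma_0-1$. Assume that the kernel of $\sigma_*+\cA_*$ in $\cX_\eta$ has a finite basis $(e_i)$ and meets the range only in $0$. Let $Z=(Z_i)$ be local functionals that are coordinates on this kernel. Suppose that
\[
(\sigma_j,\Omega_j,p_j)\to(\sigma_*,\Omega_*,p_*),\qquad\|B_j-f_Y(U_{p_j},\mu_j)\|_0\to0,
\]
and that $e_i^j\to e_i$ locally uniformly, with $\|e_i^j\|_\eta$ bounded. Then for large $j$ the maps
\[
(v,\beta)\mapsto\Big((\sigma_j+\cA_j)v-\sum_i\beta_ie_i^j,\ Zv\Big)
\]
are bijective, and $\|v\|_\eta+|\beta|$ is bounded by a fixed multiple of the norm of the image.
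\end{lemma}

\begin{proof}
Restriction to a disc is compact on the domain of $\cA_j$. By Lemma~\ref{Lweight}(a), $\sigma+\cA_j$ therefore has closed range and a finite dimensional kernel for $-\delta_\eta\le\re\sigma\le\sigma_0$. It is invertible for $\re\sigma=\sigma_0$, so its index is zero throughout. The map in the lemma then has index zero as well, and it suffices to prove the bound.

If the bound fails, then along a subsequence there are $(v_j,\beta^j)$ with $\|v_j\|_\eta+|\beta^j|=1$ whose images tend to zero. A locally uniform limit satisfies $(\sigma_*+\cA_*)v=\sum\beta_ie_i$ and $Zv=0$. The assumptions force $\beta=0$ and $v=0$. Lemma~\ref{Lweight}(a) now gives $\|v_j\|_\eta\to0$, a contradiction.
\end{proof}

Taking Fourier coefficients in $\tau$, we see from Hypothesis~\ref{Hhopf} that the lemma applies to $\sigma_*=0$ with
\[
e_0=V_0,\qquad e_1=\re(\e^{i\tau}V_1),\qquad e_2=\re(i\e^{i\tau}V_1).
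\]
Let $\zeta_0,\zeta_1$ be multiples of point evaluations of single components such that $\zeta_i(V_i)=1$. For real $v$ we put $Z_0v=[\zeta_0v]$ and $Z_1v+iZ_2v=2[\e^{-i\tau}\zeta_1v]$, and we extend each $Z_i$ complex linearly. These functionals are dual to $e_0,e_1,e_2$. For a real amplitude $a$, consider
\begin{equation}\label{LS}
\Omega Y_\tau-D\Delta Y-\omega Y_\vp-\tilde f(x,Y,p)=\sum_{i=0}^2\beta_ie_i,\qquad Z(Y-Y_*)=(0,a,0).
\end{equation}
As in \cite{VvG}, differentiability is obtained in a scale of weighted spaces.

\begin{lemma}\label{Lsmooth}
Let $m\ge2$ and let $\delta$ be small. For $(a,\Omega,p)$ near $(0,\Omega_*,p_*)$, problem \eqref{LS} has a unique solution $(Y,\beta)\in\cX_\eta\times\RR^3$. The map $\beta$ is of class $C^{m+1}$. The derivatives of $Y$ with respect to $(x,\tau,a,\Omega,p)$ up to order $m+1$ are continuous and uniformly bounded in $\cX_\eta$. At $(0,\Omega_*,p_*)$ the solution is $(Y_*,0)$.
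\end{lemma}

\begin{proof}
Put $\eta_1=\eta/N$, where $N$ will depend only on $m$. By Lemma~\ref{Lborder}, the linear problem $\cA v-\sum\beta_ie_i=g$, with $Zv$ prescribed, is uniformly solvable in each of the spaces $\cX_{j\eta_1}$, $1\le j\le2N$. This holds for $(\Omega,p)$ near $(\Omega_*,p_*)$ and all $B$ with $|B-f_Y(U_p,\mu)|\le C\delta$, if $\delta$ is small. Write $Y=U_p+v$ and take $B=f_Y(U_p,\mu)$. The residual of $U_p$ grows at most polynomially, and by \eqref{cut} the remaining nonlinearity has Lipschitz constant $C\delta$ in every weighted norm. The contraction principle gives a solution in $\cX_{\eta_1}$, which is unique in each of the above spaces.

Call a family of functions \emph{tame} if each $(x,\tau)$-derivative is $O(\e^{j\eta_1r})$ uniformly in the parameters, where $j$ depends on the order but not on $N$. Products of tame families are tame. Interior estimates show that $v$ is tame; changing frames only costs powers of $r$.

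Assume that the parameter derivatives of $v$ up to order $l\ge0$ exist and are tame, and that those of $\beta$ exist and are bounded. A difference quotient of an $l$-th derivative solves the linear problem with $B=\tilde f_Y$, or with an average of $\tilde f_Y$ if $l=0$. The right hand side is built from the known derivatives, their $\tau$- and $\vp$-derivatives, and difference quotients of derivatives of order less than $l$. It is therefore tame. If $N$ is large enough, the quotient is bounded in one of the spaces $\cX_{j\eta_1}$, and by interior estimates it is tame. Each locally uniform limit point solves the differentiated problem, whose solution is unique. So the derivatives of order $l+1$ exist and are tame. We perform $m+2$ steps, and choose $N$ larger than the finitely many exponents $j$ that are needed. The last assertion follows from uniqueness.
\end{proof}

\section{Meandering spirals}\label{meander}
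A zero of $\beta$ gives a solution of the truncated equation. For every large $R$ it satisfies \eqref{core} once $(a,\Omega,p)$ is close enough to $(0,\Omega_*,p_*)$, by Lemma~\ref{Lsmooth}. Proposition~\ref{tube} then shows that it solves the original equation \eqref{rd}, that it satisfies \eqref{arch}, and that
\begin{equation}\label{small}
\|Y-U_p\|_0\to0\qquad\text{as }(a,\Omega,p)\to(0,\Omega_*,p_*)\text{ within }\{\beta=0\}.
\end{equation}
We are thus left with a finite dimensional problem.

\begin{theorem}\label{main}
Assume Hypotheses~\ref{Hwt}--\ref{Hhopf}. Let $m\ge2$, $\eta=\eta_0/2$, and let $\delta>0$ be small.
\begin{itemize}
\item[(i)] The spiral $Y_*$ continues for small $\mu$ to rigidly rotating solutions of \eqref{rd} with a frequency $\omega^0(\mu)$ of class $C^m$. Their linearizations $\cL_\mu$ have exactly one eigenvalue $\lambda(\mu)$ near $i\Omega_*$ in $\cE_\eta$, and $\lambda$ is of class $C^1$.
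\end{itemize}
Suppose that $\re\lambda'(0)\ne0$. Then for small $|a|$ there are even $C^m$ functions $\Omega(a)$ and $p(a)=(\omega(a),\mu(a))$, equal to $\Omega_*$ and $p_*$ at $a=0$, and functions $Y^a(r,\vp,\tau)$ of period $2\pi$ in $\tau$, with the following properties.
\begin{itemize}
\item[(ii)] The function $Y^a(r,\vp-\omega(a)t,\Omega(a)t)$ is a bounded solution of \eqref{rd} on $\RR^2\times\RR$ for $\mu=\mu(a)$. For $a\neq0$ it is not a rigidly rotating or traveling wave. We have
\[
\|Y^a-Y_*-a\re(\e^{i\tau}V_1)\|_\eta\le Ca^2,\qquad\lim_{a\to0}\|Y^a-U_{p(a)}\|_0=0 .
\]
\item[(iii)] This solution is Archimedean. With $p=p(a)$ and uniformly in $t$, it equals
\[
u_p\big(k_pr+\kappa_p\log r+\vp-\omega t+\psi(x,t)\big)+O(r^{-1/2})\qquad\text{as }r\to\infty,
\]
where $\psi$ is bounded and $|\nabla\psi|+|\psi_t|=O(r^{-1/2})$.
\item[(iv)] Let $Y$ solve \eqref{rd} and have period $2\pi/\Omega$ in the frame rotating with frequency $\omega$. If $|\Omega-\Omega_*|+|p-p_*|+\|Y-U_p\|_0$ is small enough, then up to a rotation and a time shift $Y$ is one of the solutions in \textup{(i)} or \textup{(ii)}.
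\item[(v)] If $a\mu'(a)\re\lambda'(0)<0$, then the linearization at $Y^a$ has a Floquet multiplier larger than $1$ in $\cE_{2\eta}$.
\item[(vi)] Let $a\mu'(a)\re\lambda'(0)>0$ and assume Hypothesis~\ref{Hstab}. Then there are $\epsilon_0,\nu,C>0$, depending on $a$, such that the following holds. If
\[
Y(0)=Y^a(0)+z_0,\qquad\epsilon:=\sup\,(1+r)^2\sum_{j\le2}|\nabla^jz_0|\le\epsilon_0,
\]
then the solution $Y$ of \eqref{rd} with $\mu=\mu(a)$ is global, and for $t\ge0$
\[
|Y(t)-U_{p(a)}(t)|_0\le\delta,\qquad|Y(t)-\tilde Y(t)|_\eta\le C\epsilon\,\e^{-\nu t}.
\]
Here $\tilde Y$ arises from $Y^a$ by a translation, a rotation and a time shift of size at most $C\epsilon$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(i)--(iv)}]
By uniqueness in Lemma~\ref{Lsmooth}, replacing $a$ by $-a$ amounts to the shift $\tau\mapsto\tau+\pi$. So $\beta_0$ is even in $a$, and $\beta_1,\beta_2$ are odd. For $a=0$ the solution is invariant under all shifts, and hence independent of $\tau$ and $\Omega$.

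(i). We differentiate \eqref{LS} with respect to $\omega$ at $(0,\Omega_*,p_*)$. For each $x$ we have $\tilde f=f$ near $(Y_*(x),p_*)$, so that $-\cL_*\partial_\omega Y=(1+\partial_\omega\beta_0)V_0$. Since the eigenvalue $0$ is simple, $\partial_\omega\beta_0=-1$. We can thus solve $\beta_0=0$ for $\omega=\omega(a,\Omega,\mu)$. At $a=0$ this gives $\omega^0(\mu)$ and the rotating solutions.

For these solutions we restrict the linear problem of Lemma~\ref{Lborder} to the first Fourier mode, using \eqref{small}. For $\lambda$ near $i\Omega_*$ and small $\mu$ it follows that
\[
(\lambda-\cL_\mu)V=\Gamma(\lambda,\mu)V_1,\qquad\zeta_1(V)=1,
\]
has a unique solution $(V,\Gamma)$, and that $\lambda$ is an eigenvalue if and only if $\Gamma=0$. The function $\Gamma$ is analytic in $\lambda$, and it is $C^1$ by the argument of Lemma~\ref{Lsmooth}. Clearly $\Gamma(\lambda,0)=\lambda-i\Omega_*$. This proves (i) and gives $\partial_\mu\Gamma(i\Omega_*,0)=-\lambda'(0)$.

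(ii) and (iii). With $\omega$ eliminated, $(\beta_1+i\beta_2)/a$ extends to a $C^m$ function of $(a,\Omega,\mu)$ that is even in $a$. Differentiating \eqref{LS} with respect to $a$, we find that its value at $a=0$ is $\Gamma(i\Omega,\mu)$, whose linear part is $i(\Omega-\Omega_*)-\lambda'(0)\mu$. We solve the imaginary part for $\Omega=\Omega(a,\mu)$. Then
\begin{equation}\label{Q}
\beta=(0,\,aQ(a,\mu),\,0),\qquad Q(0,0)=0,\qquad\partial_\mu Q(0,0)=-\re\lambda'(0)\ne0 .
\end{equation}
The equation $Q=0$ defines $\mu(a)$, and with it the branch. The estimates follow from Lemma~\ref{Lsmooth}, \eqref{small} and \eqref{arch}. As $a\to0$, the functions
\begin{equation}\label{modes}
Y^a_\vp,\qquad a^{-1}Y^a_\tau,\qquad T^\pm=(\partial_{x_1}\pm i\partial_{x_2})Y^a
\end{equation}
stay bounded in $\cX_\eta$ and converge locally to $e_0$, $e_2$ and $(\partial_{x_1}\pm i\partial_{x_2})Y_*$. At $\tau=0$ the limits are linearly independent, since the eigenvalues $0,\pm i\Omega_*,\pm i\omega_*$ are distinct. For small $a\ne0$ the time derivative of the solution is therefore not an infinitesimal Euclidean motion.

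(iv). Rotating $Y_*$ by an angle $s$ changes $Z_0Y_*$ by $s+O(s^2)$. By the intermediate value theorem, a small rotation of $Y$ achieves $Z_0(Y-Y_*)=0$. It keeps $\|Y-U_p\|_0$ small because of \eqref{Uasy}. A shift in $\tau$ then gives $Z_2Y=0$. So $Y$ solves \eqref{LS} with $\beta=0$ and a small $a$, and we have found all such zeros above.
\end{proof}

For the remaining assertions, let $a\neq0$ be small, $T=2\pi/\Omega(a)$, and let $\cA_a$ be the operator $\cA$ with $B=f_Y(Y^a,\mu(a))$. Let $\cM$ be the time-$T$ map on $\cE_{2\eta}$ of the linearization at $Y^a$ in the rotating frame. The first two functions in \eqref{modes} lie in $\ker\cA_a$, and $(\pm i\omega+\cA_a)T^\pm=0$. Their values at $\tau=0$ span a four dimensional space $\cS_a$, on which $\cM$ is diagonalizable with eigenvalues of modulus one. Part (b) of the next lemma is the analogue of the exchange of stability formula in \cite{CR}.

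\begin{lemma}\label{Lfloq}
For small $a\ne0$ the following assertions hold.
\begin{itemize}
\item[(a)] The essential spectral radius of $\cM$ is less than $1$.
\item[(b)] There is a real number $\sigma(a)=-a\mu'(a)(\re\lambda'(0)+o(1))$ such that $\e^{\sigma(a)T}$ is an eigenvalue of $\cM$.
\item[(c)] If $\sigma(a)<0$ and Hypothesis~\ref{Hstab} holds, then $\cS_a$ is the spectral subspace of $\cM$ for the spectrum of modulus at least $1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{ivp}, $|\cM^Nz|_{2\eta}$ is bounded by $C\e^{-\nu NT}|z|_{2\eta}$ plus a compact seminorm of $z$. The measure of noncompactness of $\cM^N$ is thus at most $2C\e^{-\nu NT}$. Its $N$-th root converges to the essential spectral radius by \cite{N}.

(b) Let $\cN_a$ be the span of $Y^a_\vp$ and $a^{-1}Y^a_\tau$. By Lemma~\ref{Lborder}, for small $|\sigma|$ and $|a|$ there are unique $V$ and $b=b(\sigma,a)$ with
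\begin{equation}\label{b}
(\sigma+\cA_a)V-b\,e_1\in\cN_a,\qquad ZV=(0,1,0).
\end{equation}
The function $b$ is bounded, analytic in $\sigma$ and real for real $\sigma$. Passing to local limits, we see that $b(\sigma,a)\to\sigma$ as $a\to0$. Hence $b(\cdot,a)$ has exactly one small zero $\sigma(a)$, which is real and equals $-b(0,a)(1+o(1))$. We now differentiate \eqref{LS} along the family \eqref{Q} with respect to $a$, at the fixed value $\mu=\mu(a)$. The truncation is inactive there, and we obtain \eqref{b} with $\sigma=0$, $V=\partial_aY$ and
\[
b(0,a)=a\,\partial_aQ=-a\mu'(a)\,\partial_\mu Q=a\mu'(a)(\re\lambda'(0)+o(1)).
\]
If $\sigma(a)=0$, then $1$ is an eigenvalue by symmetry. Otherwise $V$ minus a suitable element of $\cN_a$ is a nonzero element of $\ker(\sigma(a)+\cA_a)$.

(c) Suppose that the claim fails along a sequence $a\to0$. By (a), $\cM$ then has a generalized eigenvector $z\notin\cS_a$, for an eigenvalue $\e^{\sigma T}$ with $\re\sigma\ge0$, such that $\hat z=(\cM-\e^{\sigma T})z\in\cS_a$. Necessarily $\cM\hat z=\e^{\sigma T}\hat z$ and $\re\sigma<\sigma_0-1$. We may assume that $|\im\sigma|\le\Omega/2$ and $\sigma\to\sigma_*$.

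Redefine $\cN_a$ as the span of those functions among $Y^a_\vp$, $a^{-1}Y^a_\tau$ and $\e^{ij\tau}T^\pm$, $j\in\ZZ$, whose exponents $0$, $0$ and $\pm i\omega-ij\Omega$ tend to $\sigma_*$. This space is invariant under $\cA_a$. For $\sigma_*=0$ it is the space from (b), because $\omega_*\notin\Omega_*\ZZ$. Let $z(t)$ and $\hat z(t)$ be the solutions of the linearized equation starting at $z$ and $\hat z$. Then
\[
V=\e^{-\sigma t}\big(z(t)-tT^{-1}\e^{-\sigma T}\hat z(t)\big)
\]
is $T$-periodic, $(\sigma+\cA_a)V\in\cN_a$, and $V\notin\cN_a$.

Let $\sigma_*\ne0$. Hypothesis~\ref{Hstab} shows, mode by mode in $\tau$, that the kernel of $\sigma_*+\cA_*$ is the limit of $\cN_a$ and meets the range only in $0$. Choose local coordinates $Z$ on it. Subtracting an element of $\cN_a$, we can achieve $ZV=0$. Lemma~\ref{Lborder} then gives $V=0$, a contradiction. If $\sigma_*=0$, we achieve $Z_0V=Z_2V=0$ in the same way, and Lemma~\ref{Lborder} shows that $Z_1V\neq0$. A multiple of $V$ thus solves \eqref{b} with $b=0$. So $\sigma=\sigma(a)<0$, which is again a contradiction.
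\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(v)} and \textup{(vi)}]
Assertion (v) follows from Lemma~\ref{Lfloq}(b). For (vi), fix $R$ as in Proposition~\ref{tube}. Take $a$ so small that $|p-p_*|\le1/R$, that $\|Y^a-U_p\|_0\le\delta/2$, and that $Y^a$ satisfies \eqref{core} with $1/(2R)$ on the right. Constants may now depend on $a$. Let $Y$ be the global solution of the truncated equation with the given initial value.

1) For small $s\in\RR^4$, let $Y^{a,s}$ be obtained from $Y^a$ by the corresponding translation, rotation and time shift. By \eqref{Uasy} it stays within $\delta$ of $U_p$, and so it solves the truncated equation, too. In the laboratory frame all derivatives of $Y^a$ are bounded. Hence $s\mapsto Y^{a,s}(t)\in\cE_\eta$ is $C^2$, uniformly in $t$. We work in the rotating frame and let $P^c$ be the spectral projection of $\cM$ onto $\cS_a$. The maps $s\mapsto P^cY^{a,s}(NT)$ are local diffeomorphisms into the real part of $\cS_a$, uniformly in $N\in\mathbb N_0$, since $\cM^{\pm N}$ are bounded on $\cS_a$. By Lemma~\ref{Lfloq} we can choose $\nu\in(0,\delta_\eta]$ with $\|\cM^N(I-P^c)\|\le C\e^{-2\nu NT}$.

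2) Suppose that $z=Y-Y^{a,s}$ satisfies $P^cz(NT)=0$, and put
\[
X=|s|+\sup_{0\le t\le NT}\e^{\nu t}|z(t)|_\eta .
\]
By \eqref{cut}, $z$ solves a linear equation with a coefficient $B$ that is admissible in \eqref{ivp} and satisfies $|B-f_Y(Y^a,\mu)|\le CX\e^{\eta r}$. Consequently,
\[
|z((j+1)T)-\cM z(jT)|_{2\eta}\le CX^2\e^{-\nu jT},\qquad0\le j<N .
\]
We sum the stable part forward from $0$ and the center part backward from $N$. This gives
\[
\sup_{t\le NT}\e^{\nu t}|z(t)|_{2\eta}\le C(\epsilon+|s|+X^2),\qquad|P^cz(0)|_{2\eta}\le CX^2 .
\]
The second bound implies $|s|\le C(\epsilon+X^2)$. The first one controls the local term in \eqref{ivp}. Altogether,
\begin{equation}\label{X}
X\le C_1(\epsilon+X^2),
\end{equation}
where $C_1$ does not depend on $N$.

3) We construct $s_N$ with $P^c(Y-Y^{a,s_N})(NT)=0$ and $X_N\le2C_1\epsilon$ by induction. For $N=0$, step 1) gives $s_0$ with $X_0\le C\epsilon$. Given $s_N$, we have $|(Y-Y^{a,s_N})(t)|_\eta\le C\epsilon\,\e^{-\nu NT}$ for $NT\le t\le(N+1)T$. Step 1) then yields $s_{N+1}$ with $|s_{N+1}-s_N|\le C\epsilon\,\e^{-\nu NT}$, so that $X_{N+1}\le C\epsilon$. In both cases \eqref{X} improves the bound to $2C_1\epsilon$ if $\epsilon_0$ is small. The sequence $s_N$ converges to some $s$, and $\tilde Y=Y^{a,s}$ satisfies the weighted estimate in (vi).

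4) It remains to remove the truncation. In the laboratory frame, extend $Y$ to $t<0$ by $Y^a+\max\{1+t,0\}z_0$. The extension solves the truncated equation with a forcing term $|g_0|\le C\epsilon(1+r)^{-2}$. Step 3) and interior estimates give $\|Y\|_\eta<\infty$ and \eqref{core}, if $\epsilon_0$ is small. Proposition~\ref{tube} shows that $\|Y-U_p\|_0\le\delta$. Hence $Y$ is the solution of \eqref{rd} for $t\ge0$.
\end{proof}

We end with the model from the Introduction. As with other Hopf theorems, the spectral hypotheses have to be checked separately for each system, and we do not prove them for this one.

\begin{example}{\em Excitable media.}
For $d>0$, system \eqref{barkley} has the form \eqref{rd}, and $\mu$ can be the deviation of $\alpha_1$ or $\alpha_2$ from a critical value. For models of this type, computations on large discs show the three symmetry eigenvalues and one further pair that crosses the imaginary axis, see \cite{B1,SS3}. This is the situation described by Hypotheses~\ref{Hhopf} and \ref{Hstab}, away from the resonant parameter values discussed in \cite{B2}. Wherever the hypotheses hold, Theorem~\ref{main} yields meandering spirals on the whole plane. If in addition the second derivative of $\omega(a)/\Omega(a)$ at $a=0$ is nonzero, this ratio is strictly monotone for small $a>0$. The branch then passes through rational and irrational frequency ratios alike, without frequency locking.
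\end{example}

\begin{thebibliography}{99}
\bibitem{AOT} A.~Azouani, E.~Olson and E.~S.~Titi, \emph{Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. 24 (2014).
\bibitem{B1} D.~Barkley, \emph{Linear stability analysis of rotating spiral waves in excitable media}, Phys. Rev. Lett. 68 (1992).
\bibitem{B2} D.~Barkley, \emph{Euclidean symmetry and the dynamics of rotating spiral waves}, Phys. Rev. Lett. 72 (1994).
\bibitem{BKSS} T.~Brand, M.~Kunze, G.~Schneider and T.~Seelbach, \emph{Hopf bifurcation and exchange of stability in diffusive media}, Arch. Ration. Mech. Anal. 171 (2004).
\bibitem{Br} A.~Brandt, \emph{Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle}, Israel J. Math. 7 (1969).
\bibitem{CR} M.~G.~Crandall and P.~H.~Rabinowitz, \emph{The Hopf bifurcation theorem in infinite dimensions}, Arch. Ration. Mech. Anal. 67 (1977).
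\bibitem{dR} B.~de~Rijk, \emph{Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\rm ub}$-perturbations}, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{dRW} B.~de~Rijk and J.~van~Winden, \emph{Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations}, arXiv:2601.05832.
\bibitem{DSSS} A.~Doelman, B.~Sandstede, A.~Scheel and G.~Schneider, \emph{The dynamics of modulated wave trains}, Mem. Amer. Math. Soc. 199 (2009).
\bibitem{FSSW} B.~Fiedler, B.~Sandstede, A.~Scheel and C.~Wulff, \emph{Bifurcation from relative equilibria of noncompact group actions: skew products, meanders, and drifts}, Doc. Math. 1 (1996).
\bibitem{GLS} A.~Ghazaryan, Y.~Latushkin and S.~Schecter, \emph{Stability of traveling waves for a class of reaction-diffusion systems that arise in chemical reaction models}, SIAM J. Math. Anal. 42 (2010).
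\bibitem{GLM} M.~Golubitsky, V.~G.~LeBlanc and I.~Melbourne, \emph{Meandering of the spiral tip: an alternative approach}, J. Nonlinear Sci. 7 (1997).
\bibitem{HK} L.~N.~Howard and N.~Kopell, \emph{Slowly varying waves and shock structures in reaction-diffusion equations}, Stud. Appl. Math. 56 (1977).
\bibitem{LSY} Y.~Latushkin, R.~Schnaubelt and X.~Yang, \emph{Stable foliations near a traveling front for reaction diffusion systems}, arXiv:1607.02446.
\bibitem{N} R.~D.~Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. 37 (1970).
\bibitem{PW} R.~L.~Pego and M.~I.~Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994).
\bibitem{SS1} B.~Sandstede and A.~Scheel, \emph{Superspiral structures of meandering and drifting spiral waves}, Phys. Rev. Lett. 86 (2001).
\bibitem{SS2} B.~Sandstede and A.~Scheel, \emph{Hopf bifurcation from viscous shock waves}, SIAM J. Math. Anal. 39 (2008).
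\bibitem{SS3} B.~Sandstede and A.~Scheel, \emph{Spiral waves: linear and nonlinear theory}, Mem. Amer. Math. Soc. 285 (2023); arXiv:2002.10352.
\bibitem{SSW} B.~Sandstede, A.~Scheel and C.~Wulff, \emph{Dynamics of spiral waves on unbounded domains using center-manifold reductions}, J. Differential Equations 141 (1997).
\bibitem{TZ} B.~Texier and K.~Zumbrun, \emph{Galloping instability of viscous shock waves}, Phys. D 237 (2008).
\bibitem{VvG} A.~Vanderbauwhede and S.~A.~van~Gils, \emph{Center manifolds and contractions on a scale of Banach spaces}, J. Funct. Anal. 72 (1987).
\bibitem{W} C.~Wulff, \emph{Transitions from relative equilibria to relative periodic orbits}, Doc. Math. 5 (2000).
\end{thebibliography}

\end{document}
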